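\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Harm}{\operatorname{Harm}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title{The topology of least-area lattice tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every lattice in $\R^3$, every fundamental domain of least perimeter is homeomorphic to a ball and has only discs as faces. This answers a question of Cesaroni and Novaga in dimension three. We deduce that such a domain has at least $14$ neighbours, that it is a curved truncated octahedron if it has exactly $14$, and that a solution of Kelvin's problem among lattice tilings has at most $52$ faces.
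\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

A fundamental domain of a lattice $\Lambda\subset\R^3$ is a measurable set whose translates by $\Lambda$ partition $\R^3$ up to null sets. The convex ones are the parallelohedra, which fall into the five Fedorov types. Their isoperimetric problems have now been solved. The truncated octahedron has least surface area at fixed volume, by Hales--Song~\cite{HS} and Cesaroni--Novaga~\cite{CNvolume}, and the rhombic dodecahedron has least surface area at fixed inradius, by Cesaroni--Novaga~\cite{CNrhombic}. Novaga and Song treated dimension four~\cite{NS4} and the limit of large dimension~\cite{NSasym}.

In this paper we drop the convexity assumption, as in Kelvin's original problem~\cite{Kelvin}. We write $\Vol(D)$ for the volume of a set $D$ and $\Area(D)$ for its perimeter. A fundamental domain is \emph{minimal} if it has least perimeter among all fundamental domains of the same lattice. Minimal domains exist by a theorem of Choe~\cite{Choe}, see also~\cite{CNperiodic}. Their boundaries consist of minimal surfaces, the \emph{faces}, which meet according to Plateau's laws. No parallelohedron obeys these laws, so Fedorov's classification says nothing about the true minimizers. Even their topology has been unknown: Cesaroni and Novaga~\cite[Section~3]{CNequal} ask whether the interior of a minimal domain must be homeomorphic to a ball.

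Our main result gives the answer for every three-dimensional lattice.

\begin{theorem}[Main result]\label{thm:main}
Let $D$ be a minimal fundamental domain of a lattice in $\R^3$. Then, up to a null set, $D$ is homeomorphic to a closed ball. The closure of each face of $D$ is a closed disc, and the number of faces is even and at least $14$.
\end{theorem}

Thus a minimal domain is a simple polyhedron with curved faces, and it makes sense to ask for its combinatorial type. Kelvin's cell is a curved truncated octahedron, with $\Area/\Vol^{2/3}\approx5.306$, see~\cite{PL}. It is beaten by the foam of Weaire and Phelan~\cite{WP}, which has two cell shapes, but it remains the conjectured optimum among lattice tilings. Call $D+t$, with $t\in\Lambda\setminus\{0\}$, a \emph{neighbour} of $D$ if it meets $D$.

\begin{theorem}\label{thm:kelvin}
A minimal fundamental domain $D\subset\R^3$ has at least $14$ neighbours. If it has exactly $14$, then its tiling is combinatorially equivalent to the tiling by truncated octahedra, and
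\begin{equation}\label{eq:kelvin}
 \Area(D)\ge 2^{-1/3}(18\sqrt6)^{1/2}\,\Vol(D)^{2/3}\approx5.2702\,\Vol(D)^{2/3}.
\end{equation}
\end{theorem}

The constant in \eqref{eq:kelvin} is within $0.7\%$ of Kelvin's value. When the lattice is optimized as well, which is possible by~\cite{CNequal}, we can bound the number of faces without any hypothesis on the neighbours.

\begin{theorem}\label{thm:faces}
Let $D$ minimize $\Area(D)/\Vol(D)^{2/3}$ among all fundamental domains of all lattices in $\R^3$. Then $D$ has at most $52$ faces.
\end{theorem}

Theorem~\ref{thm:main} does not follow from the usual surgery, since cutting a handle of $D$ along a disc adds area. Nor does it follow from the Gauss--Bonnet count of Kusner~\cite{Kusner}, which allows handles. In clusters with pressure differences, stable cells with handles have in fact been found numerically~\cite{Delbary}.

We use the second variation instead. Let $\Sigma$ be the image of $\partial D$ in the torus $\R^3/\Lambda$. Each handle of $D$ produces a harmonic one-form on $\Sigma$, in addition to the three coordinate forms. Harmonic forms were used as test functions on smooth surfaces by Palmer~\cite{Palmer} and Ros~\cite{Ros}, and our computation inside a face is that of Ros. We show that, after a rotation by a right angle, they are also admissible at triple junctions, and that the junction terms cancel. Unlike in the smooth case, this does not finish the proof: the resulting equations have exceptional local solutions, for instance along planar edges. We exclude these by an analysis at the vertices and a cohomological count.

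Finally, we stress what is not proved here. We cannot exclude minimal domains with more than $14$ neighbours, and Kelvin's conjecture for lattice tilings remains open. Our argument also does not apply when the domain is constrained to contain a given ball, as in~\cite{CNinradius}.

\smallskip
\noindent{\bf Plan of the paper.}
Section~\ref{sec:structure} collects the basic properties of minimal tilings and the second variation formula. Section~\ref{sec:harmonic} introduces harmonic fields and proves the key rigidity property, Proposition~\ref{prop:rigidity}. Section~\ref{sec:flexible} analyzes the exceptional solutions, and Section~\ref{sec:defect} contains the counting argument. Section~\ref{sec:mainproof} completes the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:kelvin} and~\ref{thm:faces} are deduced in Section~\ref{sec:kelvin}.

\section{Minimal tilings and the second variation}\label{sec:structure}

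From now on $D$ is a minimal fundamental domain of $\Lambda$, and $\T:=\R^3/\Lambda$. The translate $D+\lambda$ is the \emph{cell} with \emph{label} $\lambda$. Cohomology has real coefficients. We set
\[
 \theta:=\arccos(-1/3),\qquad \alpha:=\pi-\theta=1.23095\ldots
\]
Let $\mathbf Y$ be the union of three half-planes meeting at angles $2\pi/3$. Let $\mathbf T$ be the cone over the edges of a regular tetrahedron, which consists of six sectors of angle $\theta$.

We shall use the following known regularity statement.

\begin{proposition}\label{prop:regularity}
After a modification on a null set, $D$ is compact and is the closure of its interior, and $\widetilde\Sigma:=\partial D+\Lambda$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Near each of its points, $\widetilde\Sigma$ is the image of a plane, of $\mathbf Y$ or of $\mathbf T$ under a $C^{1,\delta}$ diffeomorphism, $\delta>0$, whose differential at the origin is an isometry. The two, three or four local components of the complement lie in different cells.
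\item The local sheets are minimal surfaces. Away from the points of type $\mathbf T$, they are analytic up to the curves of type $\mathbf Y$.
\item Their second fundamental form is locally square integrable on the sheets, and locally integrable along these curves, also near the points of type $\mathbf T$.
\end{enumerate}
\end{proposition}

Boundedness of $D$ and local minimality of the tiling are proved in~\cite{Choe,CNperiodic}. Part (i) is then Taylor's theorem~\cite{Taylor}, see also~\cite{CES}. Part (ii) is due to Kinderlehrer, Nirenberg and Spruck~\cite{KNS}, and part (iii) to Milman and Neeman~\cite{MN}.

Let $\Sigma:=\widetilde\Sigma/\Lambda\subset\T$, so that $\Area(D)=2\mathcal H^2(\Sigma)$. The points of type $\mathbf T$ are the \emph{vertices}, the maximal curves of type $\mathbf Y$ are the \emph{edges}, and their union is the \emph{singular graph} $\Gamma$. We denote its connected components by $\Gamma_j$; some may be circles without vertices. The \emph{faces} are the components of $\Sigma\setminus\Gamma$.

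A face $F$ lifts homeomorphically to a bounded surface in $\R^3$ lying between two cells. If its unit normal $\nu$ points from $D+\lambda$ to $D+\lambda'$, we set $t_F:=\lambda'-\lambda$. Each face is the interior of a compact orientable surface with corners, whose boundary circles we call the \emph{boundary curves} of the face.

\begin{lemma}\label{lem:connected}
The set $\partial D$ is a connected closed surface. In particular, $\Sigma$ is connected.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:regularity}(i), $D$ is a compact manifold with boundary. If it were disconnected, some face would lie between two different components of $\T\setminus\Sigma$. Translating one component of $D$ by a lattice vector would remove this face and decrease the perimeter; compare~\cite{CNinradius}. A bounded component of $\R^3\setminus D$ would contain the interior of a cell, but no nontrivial translate of $D$ lies in the convex hull of $D$. Hence $D$ and its complement are connected, and so is $\partial D$.
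\end{proof}

For a vertex $p$ of $\widetilde\Sigma$, let $\Delta_p$ be the possibly degenerate simplex spanned by the labels of the four cells at $p$.

\begin{lemma}\label{lem:degree}
The simplices $\Delta_p$ cover $\R^3$. Moreover, $\Gamma$ has a component $\Gamma_0$ for which the restriction $H^1(\T)\to H^1(\Gamma_0)$ is injective.
\end{lemma}

\begin{proof}
Let $\chi$ be a mollification of the indicator function of $D$ at a small scale, and put $g(x):=\sum_{\lambda}\chi(x-\lambda)\lambda$. Then $g(x+\lambda)=g(x)+\lambda$, so $g$ is surjective and $\int_\T\det Dg=\Vol(D)$. The cells which contribute to $g(x)$ have a common point. Thus $g$ takes its values in the simplices $\Delta_p$ and in a null set of triangles and segments. The first claim follows, since the simplices form a locally finite closed family.

Choose disjoint neighbourhoods $U_j\subset\T$ which deformation retract onto the $\Gamma_j$. If the scale is small enough, $Dg$ has rank at most one outside a compact subset of $\bigcup_jU_j$. Hence $\int_{U_j}\det Dg\ne0$ for some $j$, say $j=0$. Suppose that a nonzero constant one-form, say $dx_3$, is exact on $U_0$. Then $g_3$ is single-valued on $U_0$, while $dg_1\wedge dg_2$ has compact support there. Stokes' theorem gives $\int_{U_0}\det Dg=0$, a contradiction.
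\end{proof}

On a face we write $S:=-D\nu$ for the shape operator, $K\le0$ for the Gauss curvature, and $a^\top$ for the tangential part of a vector $a$. Minimality gives $\tr S=0$, $\Div S=0$ and $S^2=-K\,\mathrm{Id}$.

Along an edge we fix a unit tangent $\tau$ and denote the arclength derivative by a prime. On each of the three sheets, $\mu$ is the outer conormal, $\nu:=\mu\times\tau$, and $\kappa:=-\tau'\cdot\mu$ is the geodesic curvature. Summing over the three sheets,
\begin{equation}\label{eq:balance}
 \sum\mu=\sum\nu=0,\qquad \sum\kappa=0 .
\end{equation}
The three frames $(\mu,\tau,\nu)$ differ by constant rotations, so they have the same angular velocity $\Omega$. From $\tau'=\Omega\times\tau$ and $\nu'=\Omega\times\nu$ we get
\begin{equation}\label{eq:frame}
 \kappa=\Omega\cdot\nu,\qquad
 S\tau=(\Omega\cdot\mu)\tau-(\Omega\cdot\tau)\mu,\qquad
 S\mu=-(\Omega\cdot\mu)\mu-(\Omega\cdot\tau)\tau .
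\end{equation}

An \emph{admissible function} is a function $f$ on the faces which changes sign with $\nu$, is smooth up to the edges, and satisfies $\sum f=0$ along each edge. We define
\[
 \mathcal Q(f):=\int_\Sigma\bigl(|\nabla f|^2+2Kf^2\bigr)+\sum_F\int_{\partial F}\kappa f^2 .
\]
The next lemma is a form of the second variation formula in~\cite{HMRR}. We recall the calculation, since the precise boundary term matters.

\begin{lemma}\label{lem:stability}
If $f$ is admissible and $f,\nabla f$ are bounded, then $\mathcal Q(f)\ge0$.
\end{lemma}

\begin{proof}
Using logarithmic cutoffs and Proposition~\ref{prop:regularity}(iii), we may assume that $f$ vanishes near the vertices. Along an edge, the vector $\frac23\sum f\nu$ has normal component $f$ on each sheet. Hence there is a Lipschitz vector field $Y$ on $\T$, smooth on each sheet and zero near the vertices, with $Y=W+f\nu$ and $W$ tangent. For small $s$, the map $x\mapsto x+sY(x)$ takes $D$ to another fundamental domain. The second derivative of the area at $s=0$ gives
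\[
 0\le\int_\Sigma|\nabla f+SW|^2+2\det(\nabla W-fS).
\]
The integrand equals
\[
 |\nabla f|^2+2Kf^2+\Div\bigl(2fSW+W\Div W-\nabla_WW\bigr).
\]
Along an edge write $W=a\tau+b\mu$. Since $\nabla_\tau W=(Y')^\top+fS\tau$, equation \eqref{eq:frame} shows that the boundary term of one sheet is
\[
 b\,Y'\cdot\tau-a\,Y'\cdot\mu-f\,\Omega\cdot W
 =b\,Y'\cdot\tau-a\,Y'\cdot\mu-f\,\Omega\cdot Y+\kappa f^2 .
\]
The first three terms on the right sum to zero over the three sheets.
\end{proof}

\section{Harmonic fields}\label{sec:harmonic}

Let $W^{1,2}(\Sigma)$ consist of the functions which are in $W^{1,2}$ on each face and have equal traces on the three sheets at each edge. A tangent vector field $\omega$ on $\Sigma$ is \emph{harmonic} if it is locally the gradient of such a function and
\[
 \int_\Sigma\omega\cdot\nabla\varphi=0\qquad\text{for all }\varphi\in W^{1,2}(\Sigma).
\]
We denote the space of harmonic fields by $\Harm$. By minimality of the faces and \eqref{eq:balance}, it contains $a^\top$ for every $a\in\R^3$. The definition also shows that a harmonic field has zero flux through any closed curve in a face which separates $\Sigma$.

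\begin{lemma}\label{lem:hodge}
The period map $\Harm\to H^1(\Sigma)$ is an isomorphism. Every $\omega\in\Harm$ is bounded, and is analytic up to the edges. There is a unique continuous map $v:\Gamma\to\R^3$, the \emph{trace} of $\omega$, such that $\omega=v^\top$ on every sheet along $\Gamma$.
\end{lemma}

\begin{proof}
The differences of local primitives are constants, and define the class of $\omega$. An exact harmonic field is orthogonal to itself. Conversely, any class has a locally exact bounded representative, from which we subtract its orthogonal projection onto the closed subspace $\nabla W^{1,2}(\Sigma)$. This proves the first claim.

Near a point of an edge, choose on each sheet the conformal coordinate which extends arclength along the edge. A local primitive becomes a triple $u_1,u_2,u_3$ of harmonic functions on a half-disc. The differences $u_i-u_j$ vanish on the diameter, and $u_1+u_2+u_3$ satisfies the Neumann condition. By reflection they are analytic. Thus $\omega\cdot\tau$ is the same on the three sheets and $\sum\omega\cdot\mu=0$. The required vector is $v=(\omega\cdot\tau)\tau+\frac23\sum(\omega\cdot\mu)\mu$.

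It remains to consider a vertex $p$. On each of the three model cones, a harmonic function is a series of terms $r^\sigma\phi$, where $\phi$ is an eigenfunction with eigenvalue $\sigma^2$ on the link of the cone. For the plane and for $\mathbf Y$, the exponents $\sigma$ are integers. The link of $\mathbf T$ is the complete graph $K_4$ with edges of length $\theta$. If $0<\sigma\theta<\pi$, then $\phi$ is determined by its four nodal values, and these form an eigenvector of the averaging operator on $K_4$ with eigenvalue $\cos\sigma\theta$. This operator has eigenvalues $1$ and $-1/3=\cos\theta$, the latter with multiplicity three.

In all three cases, therefore, the terms with $\sigma<\pi/\theta$ are restrictions of affine functions. Hence on the cone the excess $\Phi(r):=\min_a\int_{B_r}|\nabla u-a^\top|^2$ satisfies
\[
 \Phi(r)\le(r/R)^{2\pi/\theta}\Phi(R)\qquad(r<R).
\]
Now $2\pi/\theta>2$, and in the charts of Proposition~\ref{prop:regularity} the metric differs from that of the cone by $O(r^\delta)$. Campanato's freezing argument~\cite[Chapter~III]{Giaquinta} gives $\beta>0$ and a vector $v(p)$ such that
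\[
 \int_{\Sigma\cap B_r(p)}|\omega-v(p)^\top|^2\le Cr^{2+2\beta}.
\]
At distance $r$ from $p$, the charts modelled on the plane and on $\mathbf Y$ are uniform at scale $r$. The same argument in these charts bounds a harmonic field at distance $r$ by a constant times its quadratic mean on $\Sigma\cap B_{2r}(p)$. Applying this to $\omega-v(p)^\top$ gives $|\omega-v(p)^\top|\le Cr^\beta$.
\end{proof}

Stability of $\Sigma$ imposes the following strong restrictions on every harmonic field.

\begin{proposition}\label{prop:rigidity}
Let $\omega\in\Harm$ have trace $v$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On each nonflat face $F$ we have $\omega=a_F^\top$ for a constant vector $a_F$.
\item Along each edge, $v'$ is parallel to $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $X:=\nu\times\omega$. Along an edge, $\sum X=(\sum\nu)\times v=0$. Hence the three Cartesian components $X_i$ are admissible functions.

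\subsubsection*{Step 1: the interior and boundary terms}
On a face, $X$ is dual to a harmonic one-form, so Bochner's formula gives $\tr\nabla^2X=KX$. Viewing $X$ as a map into $\R^3$, we obtain
\begin{equation}\label{eq:interior}
 \Delta X=KX+2\langle S,\nabla X\rangle\nu-S^2X=2KX+2\langle S,\nabla X\rangle\nu .
\end{equation}
The tensor $\nabla\omega$ is symmetric and traceless, so it anticommutes with the rotation by $\pi/2$. Along an edge this gives
\[
 \nu\times\nabla_\mu\omega=-\nabla_\tau\omega=-(v')^\top-(v\cdot\nu)S\tau .
\]
Therefore, by \eqref{eq:frame},
\begin{align}
 \partial_\mu X+\kappa X
 &=-(v')^\top-(v\cdot\nu)S\tau+\bigl(S\mu\cdot(\nu\times v)\bigr)\nu+\kappa\,\nu\times v\notag\\
 &=\Omega\times v-(v')^\top .\label{eq:boundary}
\end{align}

\subsubsection*{Step 2: cancellation}
Let $\eta$ be a smooth cutoff on $\T$ which vanishes near the vertices. Integration by parts gives
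\[
 \sum_{i=1}^3\mathcal Q(\eta X_i)=\int_\Sigma|\nabla\eta|^2|\omega|^2
 -\int_\Sigma\eta^2X\cdot(\Delta X-2KX)
 +\sum_F\int_{\partial F}\eta^2X\cdot(\partial_\mu X+\kappa X).
\]
The second integrand vanishes by \eqref{eq:interior}. By \eqref{eq:boundary}, the sum of the last integrand over the three sheets is $\eta^2(\sum X)\cdot(\Omega\times v-v')=0$. Since $\omega$ is bounded, the first integral tends to zero along a sequence of logarithmic cutoffs. By Lemma~\ref{lem:stability}, each $\mathcal Q(\eta X_i)$ then tends to zero.

The Cauchy--Schwarz inequality for $\mathcal Q$ now gives $\mathcal Q(X_i,f)=0$ for every admissible $f$ vanishing near the vertices. Equivalently, $\langle S,\nabla X\rangle=0$ on the faces, and the vector \eqref{eq:boundary} is the same on the three sheets at each edge. Thus $v'$ has the same projection on the three tangent planes, which proves (ii).

\subsubsection*{Step 3: the nonflat faces}
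We follow Ros~\cite{Ros}. Symmetric traceless tensors form a plane, in which $\nabla X$ is obtained from $\nabla\omega$ by a rotation through $\pi/2$. Hence $\nabla\omega=\varphi S$ for some function $\varphi$, away from the isolated zeros of $S$. Taking the divergence gives $K\omega=S\nabla\varphi$, that is, $\nabla\varphi+S\omega=0$. These two equations say that $\omega+\varphi\nu$ has zero derivative, which proves (i).
\end{proof}

\section{Flexible components}\label{sec:flexible}

We call a component $\Gamma_j$ \emph{flexible} if the trace of some harmonic field is not constant on it. We shall eventually see that there are no flexible components. Here we derive the local restrictions on them.

On a face, a harmonic field corresponds to a holomorphic one-form. If it vanishes on an open subset or along a boundary arc, then it vanishes on the face. In the same way, $\nu$ is not constant along any boundary arc of a nonflat face.

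\begin{lemma}\label{lem:continuation}
Let $\omega\in\Harm$ have trace $v$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\omega=a^\top$ on a face, then on each of its boundary curves $v=a+c\nu$ with $c$ constant.
\item If $v$ is constant on one edge of $\Gamma_j$, then it is constant on $\Gamma_j$.
\item The traces of harmonic fields on $\Gamma_j$ form a space of dimension at most four.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $v-a$ is normal to the face, and $c'=v'\cdot\nu=0$ by Proposition~\ref{prop:rigidity}(ii). Both $v$ and $\nu$ are continuous at the corners.

In (ii) we may assume that $v=0$ on the given edge. Then $\omega$ vanishes on the adjacent faces. Any edge which shares a vertex with the given one follows it on a boundary curve of one of these faces, so $v=0$ there by (i). We conclude by connectedness.

For (iii), note that some face adjacent to $\Gamma_j$ is nonflat. Otherwise all edges of $\Gamma_j$ would be straight, and a boundary curve would lift to a simple plane polygon turning by $\alpha$, in the same sense, at every corner. This is impossible because $5<2\pi/\alpha<6$. On an edge of a nonflat face we have $v=a_F+c\nu$, and by (ii) the pair $(a_F,c)\in\R^4$ determines $v$ on $\Gamma_j$.
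\end{proof}

The first part of the next proposition uses the argument of Hopf and Nitsche~\cite{Nitsche}. Corners could spoil that argument, but the four edges at a vertex prevent this.

\begin{proposition}\label{prop:flexible}
Let $\Gamma_j$ be flexible.
\begin{enumerate}[label=\textup{(\roman*)}]
\item No face adjacent to $\Gamma_j$ is a disc.
\item If $\Gamma_j$ has a vertex, then it carries at least six boundary curves.
\item If $\Gamma_j$ has no vertex, and $\gamma$ is a boundary curve of a nonflat face lying on $\Gamma_j$, then some harmonic field has nonzero flux through $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\omega$ whose trace $v$ is not constant on $\Gamma_j$, and write $v'=\rho\tau$. The function $\rho$ does not depend on the orientation of the edge. By Lemma~\ref{lem:continuation}(ii), it does not vanish identically on any edge of $\Gamma_j$. In particular, on each boundary curve of a nonflat face lying on $\Gamma_j$,
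\begin{equation}\label{eq:sphere}
 v=a_F+c\nu\qquad\text{with }c\ne0 .
\end{equation}

(i) To each boundary curve $\gamma$ on $\Gamma_j$ we associate a symmetric traceless tensor $\Theta$ on its face. We take $\Theta:=\nabla\omega$ if the face is flat, and $\Theta:=-cS$ otherwise. In both cases $\Theta$ is the real part of a holomorphic quadratic differential, and $\Theta\tau=\rho\tau$ along $\gamma$. Hence this differential is real along $\gamma$.

Near a corner, parametrize the face conformally by a half-disc $\{|w|<1,\ \operatorname{Im}w>0\}$, with the vertex at $w=0$. A $C^{0,\delta}$ metric has $C^{1,\delta}$ isothermal coordinates, and the corner is bounded by $C^{1,\delta}$ arcs. By~\cite[Theorem~3.9]{Pommerenke}, the length element $m(w)|dw|$ therefore satisfies $m(w)\asymp|w|^{\theta/\pi-1}$.

Write $\Theta=\operatorname{Re}(h\,dw^2)$. By reflection, $h$ is holomorphic in a punctured disc. Cauchy's estimate, applied to the bounded field $\omega$ in the flat case and to the Gauss map otherwise, gives
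\[
 |h(w)|\le C\,|w|^{\theta/\pi-1}\,|\operatorname{Im}w|^{-1}.
\]
The mean value inequality for $|h|^{1/2}$ on the disc of centre $w$ and radius $|w|/2$ yields $|h(w)|\le C|w|^{\theta/\pi-2}$. So $h$ has at most a simple pole.

On the real axis $\rho=h/m^2$, and $\pi/2<\theta<\pi$. Thus there are two possibilities at each corner. If $h$ has no pole, then $\rho\to0$ along both edges. If $h$ has a pole, then $\rho\to+\infty$ along one edge and $\rho\to-\infty$ along the other. At a vertex, any two of the four edges form a corner. A pole at one of these six corners would therefore force poles at all of them, and $\rho$ would have pairwise opposite signs on four edges. Hence there are no poles.

If a face adjacent to $\Gamma_j$ were a disc, its quadratic differential would extend holomorphically to the double of the disc, which is a sphere. It would then vanish, and so would $\rho$ on the boundary of the face. This is a contradiction.

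(ii) Along a given boundary curve, the normal $\nu$ is determined by the value of $v$: it is constant if the face is flat, and is given by \eqref{eq:sphere} otherwise. The six corners at a vertex have the same $v$ and pairwise nonparallel normals. They therefore belong to six different boundary curves.

(iii) Here $\Gamma_j$ lifts to a closed curve, which is not straight. At most one of its three sheets is flat. Let $\nu,\mu$ refer to the sheet of $\gamma$, and let $\bar\nu$ be the normal of another nonflat sheet. By \eqref{eq:sphere}, $a:=c\nu-\bar c\bar\nu$ is a constant vector for some constants $c,\bar c\neq0$. The function $a\cdot\mu=-\bar c\,\bar\nu\cdot\mu=\pm\frac{\sqrt3}2\bar c$ is a nonzero constant. Hence $a^\top$ has nonzero flux through $\gamma$.
\end{proof}

\section{The defect of a piece}\label{sec:defect}

Push each boundary curve slightly into its face, and call the resulting circle a \emph{rim}. The rims cut $\Sigma$ into finitely many closed \emph{blocks}: a regular neighbourhood $N_j$ of each $\Gamma_j$, and a \emph{core} for each face. Each rim has a block $N_j$ on one side and a core on the other.

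Let $Z$ be a connected union of blocks containing $N_0$, where $\Gamma_0$ is given by Lemma~\ref{lem:degree}. A \emph{piece} is a component $P$ of $\Sigma\setminus Z$ for some such $Z$. Its \emph{ends} are the rims in its frontier. Let $\Harm(P)$ be the space of harmonic fields which vanish outside $P$. By unique continuation they vanish on the faces containing the ends, so they have compact support in $P$. By Lemma~\ref{lem:hodge}, $\Harm(P)$ injects into $H^1_c(P)$. We define the \emph{defect}
\[
 e(P):=\dim H^1_c(P)-\dim\Harm(P)\ge0 .
\]
Finally, let $d(Z)$ be the dimension of the space of restrictions of harmonic fields to $Z$, and let $r(Z)$ be the rank of $H^1(\Sigma)\to H^1(Z)$.

\begin{lemma}\label{lem:count}
Summing over the components of $\Sigma\setminus Z$, we have
\begin{align}
 \dim H^1(\Sigma)&=r(Z)+\sum_P\dim H^1_c(P),\label{eq:exact}\\
 d(Z)&=r(Z)+\sum_Pe(P).\label{eq:count}
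\end{align}
A piece with $k$ ends has $e(P)\ge k-1$.
\end{lemma}

\begin{proof}
Since $Z$ is connected, the sequence $0\to\bigoplus_PH^1_c(P)\to H^1(\Sigma)\to H^1(Z)$ is exact, which gives \eqref{eq:exact}. The harmonic fields vanishing on $Z$ form the space $\bigoplus_P\Harm(P)$. Together with Lemma~\ref{lem:hodge}, this gives \eqref{eq:count}.

Consider the functions $\varphi$ on $\overline P$ which are constant near each end and vanish outside thin collars of the ends. Their differentials span a subspace of $H^1_c(P)$ of dimension $k-1$. If $\omega\in\Harm(P)$ is cohomologous to such a differential, then $\int|\omega|^2=\int_P\omega\cdot\nabla\varphi=0$, because $\omega$ vanishes on the collars. So this subspace meets $\Harm(P)$ only in zero.
\end{proof}

The next two lemmata exclude special pieces with one end. The first uses minimality, and not only stability.

\begin{lemma}\label{lem:sliding}
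Let $P$ be a piece with one end, and suppose that the block of $P$ adjacent to the end is one of the $N_j$. Then the face $F$ containing the end is not flat.
\end{lemma}

\begin{proof}
The core of $F$ lies in the connected set $\Sigma\setminus P\supset N_0$. So $F$ has exactly one boundary curve in $P$ and at least one outside. The sets $A_1:=P\setminus F$ and $A_0:=\Sigma\setminus(P\cup F)$ are compact and disjoint.

Suppose that $F$ is flat, and let $u$ be a unit vector parallel to it. There is a first $s_0>0$ for which $A_1+s_0u$ meets $A_0$, since one boundary curve of a bounded plane domain cannot be translated indefinitely without meeting the others. For $s<s_0$, move $\Sigma$ by a time-dependent vector field $\chi_su$, where $0\le\chi_s\le1$, $\chi_s=1$ near $A_1+su$, and $\chi_s=0$ near $A_0$. The face $F$ stays in its plane and keeps its area. We obtain uniformly bounded minimal domains $D_s$.

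Along a sequence $s\to s_0$ they converge in $L^1$ to a fundamental domain, which is minimal by lower semicontinuity. The perimeters converge, and hence so do the perimeter measures. The area measure of the limiting tiling therefore dominates the sum of those of $A_0$ and $A_1+s_0u$.

At a singular point the sheets have distinct tangent planes, so at most one of them belongs to $F$. Thus each $A_i$ has density at least $1$ at each of its points, and the limiting tiling has a point of density at least $2$. But the three cones in Proposition~\ref{prop:regularity} have densities $1$, $3/2$ and $3\theta/\pi<2$.
\end{proof}

\begin{lemma}\label{lem:acyclic}
A piece $P$ with one end and $H^1_c(P)=0$ is a disc contained in a face.
\end{lemma}

\begin{proof}
Let $\gamma$ be the end. The restriction $H^1(\overline P)\to H^1(\gamma)$ is injective, and $\gamma$ lifts to a closed curve $\widetilde\gamma$ in $\R^3$. Hence the coordinate forms are exact on $\overline P$, which lifts to a compact set $\widetilde P$ with frontier $\widetilde\gamma$ in $\widetilde\Sigma$.

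The boundary of any cell is connected and projects onto all of $\Sigma$. If it meets $\widetilde P$, it must therefore meet $\widetilde\gamma$. Only two cells meet $\widetilde\gamma$, so $P$ contains no edge. Thus $P$ is an orientable surface with one end and $H^1_c(P)=0$, that is, a disc.
\end{proof}

\begin{proposition}\label{prop:defect}
Every piece with $e(P)=0$ is a disc contained in a face.
\end{proposition}

\begin{proof}
Let $P$ be a counterexample with the least number of blocks. By Lemma~\ref{lem:count} it has a single end $\gamma$, which separates $\Sigma$. Let $F$ be the face containing $\gamma$, and let $B$ be the block of $P$ adjacent to $\gamma$. Set $Z:=\Sigma\setminus P$ and $Z':=Z\cup B$, and let $P_i$ be the components of $\Sigma\setminus Z'$. Applying \eqref{eq:count} to $Z$ and to $Z'$ gives
\begin{equation}\label{eq:step}
 d(Z')-d(Z)=\bigl(r(Z')-r(Z)\bigr)+\sum_ie(P_i),
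\end{equation}
where every term on the right is nonnegative. By the choice of $P$, each $P_i$ is either a disc or has $e(P_i)\ge1$.

\medskip
\noindent\textbf{Case 1: $d(Z')=d(Z)$.}
Then $r(Z')=r(Z)$ and all the $P_i$ are discs. Applying \eqref{eq:exact} to $Z$ and to $Z'$, we find $H^1_c(P)=0$. By Lemma~\ref{lem:acyclic}, $P$ is not a counterexample.

\medskip
\noindent\textbf{Case 2: $d(Z')>d(Z)$.}
A harmonic field which vanishes on $Z$ vanishes on $F$. So $B$ is not the core of $F$, and $B=N_j$ for some $j$. By Lemma~\ref{lem:sliding}, $F$ is nonflat. By Lemma~\ref{lem:continuation}, a harmonic field vanishing on $Z$ has trace $c\nu$ on the boundary curve parallel to $\gamma$, and the constant $c$ determines the field on $N_j$. Hence $d(Z')-d(Z)=1$. Moreover $\Gamma_j$ is flexible, because $\nu$ is not constant along this curve.

Every rim of $N_j$ other than $\gamma$ is an end of some $P_i$, and the $P_i$ have no other ends. By Proposition~\ref{prop:flexible}(i), none of the $P_i$ is a disc. By \eqref{eq:step} and Lemma~\ref{lem:count}, there is at most one of them, and it has at most two ends. So $\Gamma_j$ carries at most three boundary curves, and has no vertex by Proposition~\ref{prop:flexible}(ii). Part (iii) of that proposition now gives a harmonic field with nonzero flux through $\gamma$. This is impossible, since $\gamma$ separates $\Sigma$.
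\end{proof}

\section{Proof of the main result}\label{sec:mainproof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply \eqref{eq:count} to $Z=N_0$. By Lemmata~\ref{lem:degree} and~\ref{lem:continuation},
\[
 4\ge d(N_0)=r(N_0)+\sum_Pe(P)\ge3+\sum_Pe(P).
\]
Since $\dim H^1(\Gamma_0)\ge3$, the component $\Gamma_0$ has a vertex. Suppose that it is flexible. Then no component of $\Sigma\setminus N_0$ is a disc. By Proposition~\ref{prop:defect} and Lemma~\ref{lem:count}, there is only one such component, and it has at most two ends. This contradicts Proposition~\ref{prop:flexible}(ii).

Hence all traces on $\Gamma_0$ are constant, and $d(N_0)=3$. It follows that $r(N_0)=3$ and that every component of $\Sigma\setminus N_0$ has zero defect. By Proposition~\ref{prop:defect}, $\Gamma=\Gamma_0$ and every face is a disc. By \eqref{eq:exact}, $b_1(\Sigma)=3$. At a singular point of $\widetilde\Sigma$ only one sheet lies between two given cells, so the closure of a face of $D$ is an embedded closed disc.

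Let $g$ be the genus of the connected surface $\partial D$. Decomposing $\T$ into $\Sigma$ and the interior of $D$ gives $\chi(\Sigma)=\chi(D)=1-g$. For every $a\in\R^3$, the chain $\sum_F(a\cdot t_F)[F]$ is a cycle. Since the $t_F$ span $\R^3$, we have $b_2(\Sigma)\ge3$. Therefore
\[
 1-g=\chi(\Sigma)=1-3+b_2(\Sigma)\ge1 .
\]
So $\chi(\Sigma)=1$ and $\partial D$ is a sphere. It is locally flat by Proposition~\ref{prop:regularity}, and the Schoenflies theorem~\cite{Brown} shows that $D$ is a closed ball.

It remains to count the faces, which we do as in~\cite{Kusner}. If $\Sigma$ has $n$ vertices, then it has $2n$ edges and $n+1$ faces, and $D$ has $2n+2$ faces. Let $k_F$ be the number of corners of $F$, so that $\sum_Fk_F=6n$. The curvatures are integrable by Proposition~\ref{prop:regularity}(iii), and the Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
 \int_FK+\int_{\partial F}\kappa=2\pi-k_F\alpha .
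\end{equation}
Summing over the faces and using \eqref{eq:balance}, we get
\begin{equation}\label{eq:total}
 0\le-\int_\Sigma K=\sum_F(k_F\alpha-2\pi)=(6\alpha-2\pi)n-2\pi .
\end{equation}
As $6\alpha-2\pi=1.1025\ldots$, this forces $n\ge6$.
\end{proof}

\section{Comparison with the Kelvin cell}\label{sec:kelvin}

We first bound the area from below in terms of the length of the singular graph. The quadratic form used in the proof is familiar from Tartar's work on divergence-free tensors~\cite{Tartar}.

\begin{lemma}\label{lem:length}
We have $\Area(D)^2\ge3\sqrt3\,\Vol(D)\,\mathcal H^1(\Gamma)$.
\end{lemma}

\begin{proof}
Write $A:=\Area(D)$ and $V:=\Vol(D)$. For $\xi$ in $2\pi\Lambda^*$, where $\Lambda^*$ is the dual lattice, set
\[
 M(\xi):=\int_\Sigma e^{-i\xi\cdot x}(\mathrm{Id}-\nu\otimes\nu).
\]
Since $\Sigma$ is stationary, $M(\xi)\xi=0$. For $\xi\ne0$ the matrix $M(\xi)$ therefore has rank at most two, and $|\tr M|^2\le2|M|^2$. For $\xi=0$ we have $\tr M=A$ and $|M|^2\ge A^2/3$. Let $G_s(x)=V^{-1}\sum_\xi e^{-s|\xi|^2+i\xi\cdot x}$ be the heat kernel of $\T$. Then
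\[
 2\int_\Sigma\int_\Sigma G_s(x-y)\,|\nu(x)\times\nu(y)|^2
 =\frac1V\sum_\xi e^{-s|\xi|^2}\bigl(|\tr M(\xi)|^2-2|M(\xi)|^2\bigr)\le\frac{A^2}{3V}.
\]
The integrand on the left is nonnegative, so we may keep only the pairs of points near an edge, and let $s\to0$. For two half-planes at angle $2\pi/3$, the double integral of the Euclidean heat kernel is $1/(6\sin\frac{2\pi}3)$ per unit length of their common edge. Each of the six ordered pairs of sheets thus contributes $\frac13\sin\frac{2\pi}3$ per unit length. Hence the lower limit of the left-hand side is at least $\sqrt3\,\mathcal H^1(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kelvin}]
Let $\mathcal N$ be the set of $t\ne0$ for which $D+t$ is a neighbour. It is symmetric and generates $\Lambda$. Every face has a corner, so $\mathcal N$ is the set of edge vectors of the simplices $\Delta_p$.

\subsubsection*{Step 1: the labels}
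By Lemma~\ref{lem:degree}, some $\Delta_p$ is nondegenerate. Choose linear coordinates in which its edge vectors form the set $R$ of the twelve permutations of $(\pm1,\pm1,0)$. Up to translation, the only simplices with all edges in $R$ are $\pm\Delta_p$. Their translates by the lattice $\Z R$ fill only one third of space. By Lemma~\ref{lem:degree}, $\mathcal N\ne R$, so $D$ has at least $14$ neighbours.

Suppose now that $\mathcal N=R\cup\{\pm u\}$. Since $\Gamma$ is connected, some simplex with an edge $u$ shares a triangle with a simplex whose edges all lie in $R$. At most two of its three remaining edges equal $\pm u$, so $u\in\Z R$ and $\Lambda=\Z R$. By Lemma~\ref{lem:degree} again, some nondegenerate simplex has an edge $u$. Its other five edges lie in $R$, and form two adjacent faces of an octahedron with diagonal $u$. We may thus assume that $u=(0,0,2)$.

The form $q(x):=2x_1^2+2x_2^2+x_3^2$ makes $\Lambda$ a BCC lattice. It equals $3$ on four pairs $\pm t\in\mathcal N$ and $4$ on the other three. Up to translation, there are six simplices with all edges in $\mathcal N$: the two above, and four around $u$. These are the Delaunay simplices of $q$. Each has four edges with $q=3$ and two with $q=4$, and all six occur by Lemma~\ref{lem:degree}.

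\subsubsection*{Step 2: the number of vertices}
For $a\in\R^3$, the function equal to $a\cdot t_F$ on each face $F$ is admissible. Since $q$ is a sum of squares of linear forms, Lemma~\ref{lem:stability} and \eqref{eq:GB} give
\[
 \sum_Fq(t_F)(2\pi-k_F\alpha)\ge-\sum_Fq(t_F)\int_FK\ge-3\int_\Sigma K .
\]
By \eqref{eq:total}, this becomes
\[
 \alpha\sum_F\bigl(q(t_F)+3\bigr)k_F\le2\pi\sum_F\bigl(q(t_F)+3\bigr).
\]
Counting corners by vertices, the left-hand side is $38\alpha n$. At least four of the $n+1$ faces have $q(t_F)=3$, so the right-hand side is at most $2\pi(7n+3)$. Hence
\[
 n\le\frac{6\pi}{38\alpha-14\pi}<6.75 .
\]
So $n=6$, and each Delaunay simplex occurs at exactly one vertex of $\widetilde\Sigma$. Each Delaunay triangle lies in two simplices, and so corresponds to exactly one edge. The seven faces of $\Sigma$ correspond to the seven pairs in $\mathcal N$. The tiling is therefore combinatorially equivalent, with the same labels, to the Voronoi tiling of the BCC lattice.

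\subsubsection*{Step 3: the area}
We return to Euclidean coordinates. Write $\Lambda=L\Lambda_0$, compatibly with the labels, where $\Lambda_0$ is the BCC lattice of covolume $4$. Its Voronoi tiling has twelve edges per period, each of length $1/\sqrt2$. Their unit directions $\tau_e$ satisfy $\sum_e\tau_e\otimes\tau_e=4\,\mathrm{Id}$, and the four outgoing directions at each vertex sum to zero.

Let $y_e$ be the chord of the corresponding edge of $\widetilde\Sigma$. By the last property, $\sum_ey_e\otimes\tau_e$ is unchanged by periodic displacements of the vertices, so it equals $2\sqrt2\,L$. The triangle inequality for the trace norm and the AM--GM inequality give
\[
 \mathcal H^1(\Gamma)\ge\sum_e|y_e|\ge6\sqrt2\,|\det L|^{1/3}=6\sqrt2\,\bigl(\Vol(D)/4\bigr)^{1/3}.
\]
(For parallelohedra this is L\'angi's mean width bound~\cite{Langi}.) Lemma~\ref{lem:length} now yields \eqref{eq:kelvin}.
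\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
Normalize $\Vol(D)=1$ and write $A:=\Area(D)$. Comparison with the truncated octahedron gives $A<5.315$. Stationarity under volume-preserving linear maps gives
\begin{equation}\label{eq:isotropy}
 \int_{\partial D}\nu\otimes\nu=\frac A3\,\mathrm{Id}.
\end{equation}

\subsubsection*{Step 1: the lattice}
Take a Korkine--Zolotarev reduced basis of $\Lambda$, and use its Gram--Schmidt directions as coordinate axes. The Gram--Schmidt lengths satisfy $\beta_1\beta_2\beta_3=1$ and $\beta_{j+1}\ge\frac{\sqrt3}2\beta_j$. The sections of $D$ by lines parallel to the first axis have length at most $\beta_1$. Its sections by planes orthogonal to the third axis have area at most $1/\beta_3$. The coarea formula, the isoperimetric inequality in these sections, and \eqref{eq:isotropy} give
\[
 \frac2{\beta_1}\le\int_{\partial D}|\nu_1|\le\frac A{\sqrt3},\qquad
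 2\sqrt{\pi\beta_3}\le\int_{\partial D}\sqrt{1-\nu_3^2}\le A\sqrt{\frac23}.
\]
Hence $\beta_1\ge0.65$ and $\beta_3\le1.5$. The reduction inequalities then place all three $\beta_j$ in $[0.65,1.5]$. The function $\sum_j\beta_j^{-2}$ is convex in the $\log\beta_j$, so it is largest at an extreme point of this region:
\begin{equation}\label{eq:beta}
 \sum_j\beta_j^{-2}\le0.65^{-2}+1.5^{-2}+0.975^2<3.77 .
\end{equation}

\subsubsection*{Step 2: the test functions}
For $\xi\in\R^3$ and a face of $\widetilde\Sigma$ whose normal points from $D+\lambda$ to $D+\lambda'$, set
\[
 f_\xi(x):=e^{i\xi\cdot(x-\lambda')}-e^{i\xi\cdot(x-\lambda)}.
\]
This function is $\Lambda$-periodic, and its real and imaginary parts are admissible. We have $|f_\xi|^2=2-2\cos(\xi\cdot t_F)$ and $|\nabla f_\xi|^2\le4|\xi^\top|^2$.

Average over $\xi$ in the box $\prod_j[-\pi/\beta_j,\pi/\beta_j]$. For $t\in\Lambda\setminus\{0\}$, the last nonzero coordinate $t_j$ is a multiple of $\beta_j$, so $\cos(\xi\cdot t)$ has mean zero. Thus $|f_\xi|^2$ has mean $2$ on every face, and the boundary terms of $\mathcal Q$ cancel by \eqref{eq:balance}. By \eqref{eq:isotropy}, $\int_\Sigma|\xi^\top|^2=A|\xi|^2/3$. Lemma~\ref{lem:stability} and \eqref{eq:beta} therefore give
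\[
 -\int_\Sigma K\le\frac A3\cdot\frac{\pi^2}3\sum_j\beta_j^{-2}<22 .
\]
By \eqref{eq:total}, $n<(22+2\pi)/1.1025<26$. Hence $D$ has $2n+2\le52$ faces.
\end{proof}

\end{document}
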